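\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\MTW}{\mathrm{MTW}}
\newcommand{\cexp}{\text{c-exp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Ma-Trudinger-Wang costs on every closed manifold]
{Costs satisfying the strong Ma-Trudinger-Wang condition on every closed Riemannian manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
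Let $d$ be the distance on a complete Riemannian manifold whose curvature tensor is bounded
together with two of its derivatives. We show that the cost $\log\cosh(kd)$ satisfies the strong
Ma-Trudinger-Wang (MTW) condition for all large $k$, whatever the sign of the curvature. On every
closed manifold, the optimal maps of this cost between smooth positive densities are smooth
diffeomorphisms. As a corollary, the cut time of any complete manifold is locally semiconcave.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ and $\nu$ be probability measures on a Riemannian manifold $M$ and let $c$ be a function
on $M\times M$. An optimal map is a minimizer of
\[
\int_M c(x,\varphi(x))\,d\mu(x)
\]
among the maps $\varphi$ which send $\mu$ to $\nu$. Its regularity is governed by the conditions of
Ma, Trudinger, and Wang \cite{MTW}, which are recalled in section 2. For the squared distance these
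conditions are very restrictive. By Loeper's work \cite{Lo}, one negative sectional curvature is
enough to produce smooth positive densities whose optimal map is discontinuous.

Lee and Li \cite{LL} got around this obstruction by changing the cost. They characterized the
functions $l$ for which $l\circ d$ satisfies the MTW conditions when the curvature is constant, and
they found four examples in curvature $-1$. One of them is $\log\cosh d$, which satisfies the weak
condition. Nguyen \cite{Ng} later gave several families of examples on spheres and hyperbolic
spaces, and the criterion of \cite{LL} was applied to unbalanced transport in \cite{GGV}. These
results rest on the explicit geometry of space forms.

Here we remove the assumption of constant curvature. Manifolds are smooth, connected, and of
dimension $n\geq2$, and $R$ denotes the curvature tensor.

\begin{thm}\label{main}
There are constants $\eps_n,\kappa>0$, depending only on $n$, with the following property. Let $M$
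be complete and let $k>0$ satisfy
\begin{equation}\label{hyp}
|\nabla^jR|\leq\eps_nk^{2+j}\qquad(j=0,1,2).
\end{equation}
Then the cost
\[
c=\log\cosh(kd)
\]
satisfies the strong MTW condition outside the cut locus. Moreover,
$\MTW_x(\xi,p,\eta)\geq\kappa|\xi|^2|\eta|^2$ there for all $\xi$ and $\eta$, orthogonal or not.
\end{thm}

On a closed manifold, or on any cover of one, (\ref{hyp}) holds for all large $k$. In the presence of
a cut locus, a regularity theory also needs global convexity properties. They hold with no further
assumption.

\begin{thm}\label{global}
Under the assumptions of Theorem \ref{main}, the set
$\{-\partial_xc(x,y):y\notin\mathrm{cut}(x)\}$ is convex for each $x$. For each $x'\in M$, the function
\[
p\mapsto c(x,\cexp_xp)-c(x',\cexp_xp)
\]
is convex on this set.
\end{thm}

\begin{thm}\label{regular}
Let $M$ be any closed Riemannian manifold, let $k$ satisfy (\ref{hyp}), and let
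$c=\log\cosh(kd)$. Let $\mu$ and $\nu$ be probability measures with densities $f$ and $g$.
\begin{enumerate}
\item If $f$ and $g$ are bounded away from $0$ and $\infty$, then the optimal map is a
homeomorphism. The map and its inverse are H\"older continuous with exponent $1/(16n+2)$.
\item If $f$ and $g$ are smooth and positive, then the optimal map is a smooth diffeomorphism,
and its graph does not meet the cut locus.
\end{enumerate}
\end{thm}

The number $k$ does not depend on the measures, and conjugate points in the cut locus are allowed.
For comparison, Loeper and Villani \cite{LV} proved smoothness for the squared distance assuming
a strong MTW condition and a nonfocal cut locus. The recent preprints \cite{O1,O2} obtain convex
injectivity domains and bi-H\"older optimal maps for the squared distance with conjugate points
allowed. They assume the weak MTW condition, which forces nonnegative curvature. We do not use them.

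Theorem \ref{global} has a purely Riemannian consequence.

\begin{cor}\label{cut}
Let $x$ be a point of a complete Riemannian manifold. The cut time $t_{cut}$ is locally
semiconcave on the part of the unit sphere of $T_xM$ where it is finite.
\end{cor}

The cut time was known to be locally Lipschitz \cite{IT,LN}, and the first conjugate time was known
to be locally semiconcave \cite{CR}. On surfaces, semiconvexity of the injectivity domains was proved
in \cite{FRV2} under an additional assumption on the focal locus.

Finally, the bound on $\nabla^2R$ cannot be dropped from Theorem \ref{main}, even if one may choose
another function of the distance.

\begin{thm}\label{sharp}
There is a complete metric on $\Real^n$ with $R$ and $\nabla R$ bounded such that, for every smooth
even function $l$ with nowhere vanishing $l''$, the cost $l\circ d$ fails the weak MTW condition at
some pair of points outside the cut locus.
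\end{thm}

\begin{rem}
A lower bound on $k$ is also necessary. If $\xi,\eta$ are orthonormal and span a plane of curvature
$K$, the Taylor expansion of $d^2$ gives $\MTW_x(\xi,0,\eta)=1+K/k^2$. Thus the example
$\log\cosh d$ of \cite{LL} is the borderline member of our family. We have not optimized $\eps_n$
or the H\"older exponent.
\end{rem}

The idea of the proof is that $\cexp_x$ spreads a bounded ball over all of $M$. Along a line in this
ball, the distance $t$ from $x$ has second derivative at least of order $e^{2kt}$. The Hessian of the
distance decreases in $t$, and so we gain a term of the good sign which outweighs all the terms
coming from the variation of the curvature.

Some of the tools are borrowed. Jacobi fields were used to compute the MTW curvature in
\cite{LM,LL}, and the monotonicity in $t$ just mentioned underlies \cite{CR}. In section 5 we extend
the MTW curvature up to the conjugate locus, following Figalli, Rifford, and Villani \cite{FR,FRV1},
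and we adapt the convexity argument of Kim and McCann \cite{KM}. The property in Theorem
\ref{global} is nonnegative cross-curvature in the global sense of \cite{LTV}. Section 6 uses Loeper's
volume argument \cite{Lo} and the maximum principle of \cite{MTW}. The additional ingredient there
is Lemma \ref{Z}, which keeps the optimal map away from conjugate points.

\section{Background: The Ma-Trudinger-Wang curvature}

We identify vectors and covectors by the metric. Let $l$ be smooth and even with $l''$ nowhere zero.
By \cite[section 2]{LL}, outside the cut locus the cost $c=l\circ d$ is smooth, the map
$y\mapsto-\nabla_xc(x,y)$ is a diffeomorphism onto its image, and its inverse is
\[
\cexp_x(l'(t)v)=\exp_x(tv),\qquad|v|=1.
\]
Let $F(p)$ be the Hessian of $c(\cdot,\cexp_xp)$ at $x$, regarded as a quadratic form or as a
symmetric operator. The MTW curvature is
\[
\MTW_x(\xi,p,\eta)=-\tfrac32\,\partial_\eta^2F(p)(\xi,\xi),
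\]
where $\partial_\eta$ is the derivative in $p$ in the direction $\eta$. The \textbf{weak MTW
condition} asks that this be nonnegative when $\ip\xi\eta=0$. The \textbf{strong MTW condition}
asks in addition that it be positive when $\xi$ and $\eta$ are orthogonal and nonzero.

Multiplying the metric by $k^2$ reduces Theorems \ref{main}--\ref{regular} to the case $k=1$.
Except in section 7, we therefore assume that $l=\log\cosh$ and
\begin{equation}\label{hyp1}
|R|,\ |\nabla R|,\ |\nabla^2R|\leq\eps\leq\tfrac1{16}.
\end{equation}
For $p$ in the open unit ball $B_x$ of $T_xM$, we always write
\[
p=zv,\qquad|v|=1,\qquad z=|p|=\tanh t,\qquad E_x(p)=\exp_x(tv).
\]
Let $t_{conj}(v)\geq t_{cut}(v)$ be the first conjugate time and the cut time. Both are continuous
with values in $(0,\infty]$. Define subsets of $B_x$ by
\[
\cI_x=\{t<t_{cut}(v)\},\quad\cM_x=\{t\leq t_{cut}(v)\},\quad\cN_x=\{t<t_{conj}(v)\}.
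\]
Then $\cI_x$ is the interior of $\cM_x$, the map $E_x$ sends $\cM_x$ onto $M$, and $E_x=\cexp_x$ on
$\cI_x$. We will use two standard facts. A point $p\in\cM_x\cap\cN_x$ belongs to $\cI_x$ if no other
point of $\cM_x$ has the same image. For $p\in\cM_x$, the vector $-p$ is a supergradient of
$c(\cdot,E_x(p))$ at $x$.

If $p\in\cN_x$, the geodesics close to $\exp_x(sv)$, $0\leq s\leq t$, are determined by their
endpoints. Applying $l$ to their lengths gives a smooth function $\hat c\geq c$ near $(x,E_x(p))$,
which we call the \emph{branch} defined by $p$. At that point $\nabla_x\hat c=-p$, and we extend $F$
smoothly to $\cN_x$ by $F(p)=\nabla^2_x\hat c$.

\section{The Ma-Trudinger-Wang curvature and the index form}

For $w\in T_xM$, let $\cR(w)$ be the curvature tensor at $\exp_xw$, carried back to $x$ by parallel
translation along the geodesic. Put $K_{s,v}\xi=\cR(sv)(\xi,v)v$, with the sign for which the Jacobi
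equation along $\exp_x(sv)$ reads
\[
J''+K_{s,v}J=0.
\]
Let $A=A(t,v)$ be the matrix solution with $A(0)=0$ and $A'(0)=\Id$. In parallel frames, the
differential of $\exp_x$ at $tv$ is $A/t$.

Until section 6, $C$ denotes constants depending only on $n$. The letter $\Theta=\Theta(t)$ denotes
any function of the form
\[
C(1+t)^Ce^{C\sqrt\eps\,t}.
\]
Both may change from line to line. The next lemma is proved in the appendix.

\begin{lem}\label{growth}
The following bounds hold.
\begin{enumerate}
\item The derivatives of $w\mapsto\cR(w)$ of order at most two are bounded by $\eps\Theta(|w|)$.
\item For a Jacobi field $J$, the values of $|J|+|J'|$ at any two points of $[0,t+1]$ are comparable
up to a factor $\Theta(t)$.
\item The derivatives of $A$ and $A'$ in $(t,v)$ of order at most two are bounded by $\Theta(t)$.
\end{enumerate}
\end{lem}

For a Lipschitz curve $X:[0,t]\to T_xM$, let
\[
I(t,v;X)=\int_0^t\Big(|X'\wedge v|^2-\ip{K_{s,v}X}{X}\Big)ds.
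\]
This is the index form of the part of $X$ normal to $v$. Let $0\neq p\in\cN_x$ and write
$\xi=av+\xi_1$ with $\xi_1\perp v$. Let $J$ be the Jacobi field with $J(0)=\xi_1$ and $J(t)=0$, and put
\begin{equation}\label{m}
m=|J'(t)|.
\end{equation}

\begin{lem}\label{index}
We have
\begin{equation}\label{F}
F(p)(\xi,\xi)=l''(t)a^2+l'(t)\min\{I(t,v;X):X(0)=\xi,\ X(t)=0\},
\end{equation}
and $X$ is a minimizer when its normal part is $J$. Moreover $F\leq\Id$, and for $t\geq1$
\begin{equation}\label{compare}
|\xi_1|+|F\xi_1|\leq\Theta m,\qquad|A^{-1}|\leq\Theta(1+|F|).
\end{equation}
\end{lem}

\begin{proof}
Formula (\ref{F}) is the second variation formula combined with the index lemma. Here $l'=z$ and
$l''=1-z^2$. The choice $X=\xi\sinh(t-s)/\sinh t$ gives $F\leq\Id$.

Since $F\xi_1=-zJ'(0)$, Lemma \ref{growth} shows that $m$ and $|\xi_1|+|F\xi_1|$ are comparable up
to a factor $\Theta$. The Wronskian $A^TJ'-(A')^TJ$ is constant, so $J'(t)=-(A^T)^{-1}\xi_1$. As
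$Av=tv$, the bound on $A^{-1}$ follows.
\end{proof}

We will differentiate along lines $p+\tau\eta$. Dots denote derivatives in $\tau$, and $\eta_1$ is the
part of $\eta$ normal to $v$. We have $\dot z=\ip v\eta$, $\dot v=\eta_1/z$, and
\[
\dot t=\dot z\cosh^2t,\qquad\ddot t=2z\,\dot t^{\,2}+z^{-1}|\eta_1|^2\cosh^2t.
\]
Put $Q=\dot t^{\,2}+|\eta_1|^2\cosh^2t$. If $z\geq9/10$, then $|\ddot v|\leq C|\eta||\eta_1|$ and
\begin{equation}\label{Q}
\ddot t\geq Q\geq|\eta|^2\cosh^2t,\qquad\ddot t-\dot t^{\,2}\geq\tfrac45Q.
\end{equation}
In particular $|\dot t||\eta|+|\eta|^2\leq2Q/\cosh t$. So if a function $\phi(t,z,v)$ has first and
second derivatives bounded by $b$, then
\begin{equation}\label{chain}
\ddot\phi=\phi_t\,\ddot t+\phi_{tt}\,\dot t^{\,2}+O(bQ/\cosh t).
\end{equation}

\section{The Ma-Trudinger-Wang conditions under curvature bounds}

Theorem \ref{main} is contained in the following statement, which is valid up to the conjugate locus.

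\begin{thm}\label{concave}
There are $\eps_n>0$ and $0<\kappa\leq1/2$ such that (\ref{hyp1}) with $\eps\leq\eps_n$ implies
\[
-\partial_\eta^2F(p)(\xi,\xi)\geq\kappa|\xi|^2|\eta|^2\qquad(p\in\cN_x,\ \xi,\eta\in T_xM).
\]
\end{thm}

The constants are chosen in the following order. First we take $\eps$ so small that the finitely many
functions $\Theta$ in the next two lemmas are at most $Ce^{t/2}$. Then we choose $T\geq10$, depending
only on $n$, so large that $\Theta/\cosh t$ is as small as those proofs require for $t\geq T$. Finally we
decrease $\eps$ once more to handle $t\leq T$.

\begin{lem}\label{far}
Let $p_0=z_0v_0\in\cN_x$ have $t_0\geq T$, let $\xi\in T_xM$, and let $m$ be given by (\ref{m}) at
$p_0$. There is a smooth function $\Phi\geq F(\cdot)(\xi,\xi)$ near $p_0$, with equality at $p_0$,
such that
\[
-\partial_\eta^2\Phi(p_0)\geq\big(\tfrac12|\xi|^2+m^2\big)|\eta|^2\qquad(\eta\in T_xM).
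\]
\end{lem}

\begin{proof}
Write $\xi=av_0+\xi_1$ and let $J$ be the Jacobi field associated with $p_0$. We regard $J$ as a fixed
curve in $T_xM$. By Lemma \ref{growth}, $J$ and its first three derivatives are bounded by $\Theta m$
on $[0,t_0+1]$. Let $\chi(s)=\max(1-s/3,0)$. For $t$ near $t_0$, set
\[
Y_t(s)=J(s)-\chi(t-s)J(t),\qquad X_t(s)=Y_t(s)+a\chi(s)v_0.
\]
Then $X_t(0)=\xi$ and $X_t(t)=0$. Define
\begin{equation}\label{Phi}
\Phi(p)=(1-z^2)\ip v\xi^2+zI(t,v;X_t).
\end{equation}
By Lemma \ref{index}, $\Phi$ touches $F(\cdot)(\xi,\xi)$ from above at $p_0$. We have
\[
\Phi=|\xi|^2-\ip p\xi^2+\Psi,\qquad\Psi=zI(t,v;X_t)-|\xi\wedge v|^2.
\]
Expand $\Psi=\Psi_0+a\Psi_1+a^2\Psi_2$ in powers of $a$. We estimate the second derivative of each
term at $p_0$ in the direction $\eta$.

Since $\int(\chi')^2=1/3$ and $\int\chi^2=1$, we have
\[
\Psi_2=zI(t,v;\chi v_0)-|v_0\wedge v|^2\leq-(\tfrac23-\eps)|v_0\wedge v|^2.
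\]
Both sides vanish at $p_0$, so $\ddot\Psi_2\leq-|\dot v|^2\leq-|\eta_1|^2$.

The coefficient $\Psi_1$ involves only the interval $[0,3]$, on which $Y_t=J$. It is therefore a
function of $(z,v)$ alone, and its first two derivatives are bounded by $\Theta m$. It vanishes when
$v=v_0$. Hence $|\ddot\Psi_1|\leq\Theta m|\eta||\eta_1|$, and by (\ref{Q})
\[
|a\ddot\Psi_1|\leq\tfrac12a^2|\eta_1|^2+\Theta m^2Q/\cosh^2t.
\]

It remains to treat $\Psi_0=zI_0(t,v)-|\xi_1\wedge v|^2$, where $I_0(t,v)=I(t,v;Y_t)$. Split this
integral at $s=t-3$ and use $t-s$ as the variable in the second part. We then see from Lemma
\ref{growth} that $I_0$ is smooth and that its derivatives of order at most two are bounded by
$\Theta m^2$. When $v=v_0$, the curve $J$ solves the Jacobi equation, and integration by parts gives
\[
I_0(t,v_0)=-\ip{J(0)}{J'(0)}-\ip{J(t)}{J'(t)}+I\big(t,v_0;\chi(t-\cdot)J(t)\big).
\]
The last term lies between $0$ and $\frac12|J(t)|^2$. Since $J(t_0)=J''(t_0)=0$, it follows that
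\[
\partial_tI_0(t_0,v_0)=-m^2,\qquad\partial_t^2I_0(t_0,v_0)\leq m^2.
\]
By (\ref{Q}) and (\ref{chain}),
\[
\ddot\Psi_0\leq-zm^2(\ddot t-\dot t^{\,2})+\frac{\Theta m^2Q}{\cosh t}
\leq-\Big(\frac{18}{25}-\frac\Theta{\cosh t}\Big)m^2Q.
\]

Adding the three estimates, we obtain for large $T$
\[
-\ddot\Phi\geq2\ip\xi\eta^2+\tfrac12a^2|\eta_1|^2+\tfrac12m^2|\eta|^2\cosh^2t.
\]
By (\ref{compare}), $m^2\cosh^2t\geq3|\xi_1|^2+2m^2$ for large $T$. Finally, the identity
$a\dot z=\ip\xi\eta-\ip{\xi_1}{\eta_1}$ gives
\[
|\xi|^2|\eta|^2=a^2\dot z^2+a^2|\eta_1|^2+|\xi_1|^2|\eta|^2
\leq2\ip\xi\eta^2+a^2|\eta_1|^2+3|\xi_1|^2|\eta|^2.
\]
The lemma follows.
\end{proof}

The same mechanism controls the Jacobian of $E_x$. This will be needed only in section 6.

\begin{lem}\label{Z}
Let $p\in\cN_x$ with $t\geq T$. Then $|(A-A')^{-1}|\leq\Theta$, the matrix $Z=A(A-A')^{-1}$ is
symmetric and positive definite, and
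\[
\tr(Z^{-1}\partial_\eta^2Z)\leq\big(C\cosh^4t-\tfrac12\tr Z^{-1}\big)|\eta|^2.
\]
\end{lem}

\begin{proof}
Write $K=K_{t,v}$. The symmetric matrix $S=A'A^{-1}$ satisfies $S_t=-S^2-K$. By Riccati
comparison, $S\leq\sqrt\eps\coth(\sqrt\eps\,t)\leq1/2$. Hence $Z=(\Id-S)^{-1}$ satisfies $0<Z\leq2$.
For any $\zeta$, Lemma \ref{growth} gives
\[
|\zeta|\leq\Theta(|A\zeta|+|A'\zeta|)\leq5\Theta|(A-A')\zeta|.
\]
This bounds $(A-A')^{-1}$. It follows that the first two derivatives of $Z$ in $(t,v)$ are bounded by
$\Theta$.

The Riccati equation becomes $Z_t=-(Z-\Id)^2-ZKZ$. From this equation and its derivative in $t$,
both $Z_t+\Id$ and $Z_{tt}+2\Id$ have the form $ZP+P^TZ$ with $|P|\leq C$. Therefore
\[
\tr(Z^{-1}Z_t)\leq C-\tr Z^{-1},\qquad\tr(Z^{-1}Z_{tt})\leq C-2\tr Z^{-1}.
\]
By (\ref{chain}),
\[
\tr(Z^{-1}\ddot Z)\leq C(\ddot t+\dot t^{\,2})-\big(\ddot t-\Theta Q/\cosh t\big)\tr Z^{-1},
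\]
and (\ref{Q}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
For $t\geq T$ we apply Lemma \ref{far}. For $t\leq T$ we compare with Euclidean space, where $F$ equals
\[
F^0(p)(\xi,\xi)=(1-z^2)a^2+\frac zt|\xi_1|^2.
\]
Since $\int_0^1(1-\sigma^2z^2)^{-1}d\sigma=t/z$, minimizing separately over the components parallel
and normal to $v$ gives
\[
F^0(p)(\xi,\xi)=-\ip p\xi^2+\min_Y\int_0^1\big(|Y|^2-\sigma^2|Y\wedge p|^2\big)d\sigma.
\]
Here $Y$ ranges over continuous curves with $\int_0^1Y\,d\sigma=\xi$. Freezing the minimizer $Y$ at
$p$, we get
\[
-\partial_\eta^2F^0(p)(\xi,\xi)\geq2\ip\xi\eta^2+2\int_0^1\sigma^2|Y\wedge\eta|^2d\sigma.
\]
If the right side vanishes, then $\ip\xi\eta=0$ and $\xi\wedge\eta=0$, so $\xi=0$ or $\eta=0$. By
compactness, the left side is at least $2\kappa|\xi|^2|\eta|^2$ on $\{t\leq T\}$ for some
$0<\kappa\leq1/2$.

For small $\eps$ we have $\{t\leq T\}\subset\cN_x$, and
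\[
F(p)-F^0(p)=\frac zt\big(H(tv)-\Id\big),
\]
where $H(w)$ is the Hessian of the branch of $d^2/2$ along $\exp_x(sw)$. That is,
$H(w)\xi=-X'(0)$, where
\[
X''+\cR(sw)(X,w)w=0,\qquad X(0)=\xi,\quad X(1)=0.
\]
By Lemma \ref{growth}, the coefficient of this equation is $O(\eps)$ in $C^2$ as a function of $w$ on
$\{|w|\leq T\}$. So the same holds for $H-\Id$. Since $z/t$ and $tv$ are smooth functions of $p$, the
difference $F-F^0$ is $O(\eps)$ in $C^2$ on $\{t\leq T\}$. The theorem follows for small $\eps$.
\end{proof}

From now on $\eps\leq\eps_n$.

\section{The Ma-Trudinger-Wang conditions and the cut locus}

We say that $\ddot h\geq b$ at $\tau_0$ \emph{in the barrier sense} if, for every $\delta>0$, some smooth
function touches $h$ from below at $\tau_0$ and has second derivative at least $b-\delta$ there. The
maximum principle applies to such inequalities. In particular, a continuous function with
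$\ddot h\geq0$ everywhere is convex.

\begin{lem}\label{Nconvex}
The set $\cN_x$ is convex.
\end{lem}

\begin{proof}
The function $\psi=(1-|p|^2)^{-1}-\tr F$ is locally convex on $\cN_x$ by Theorem \ref{concave}. At a
boundary point of $\cN_x$ inside $B_x$ we have $\det A=0$. So (\ref{compare}) and $F\leq\Id$ show that
$\psi\to\infty$ at the whole boundary of $\cN_x$.

Consider the pairs of points which are joined by a segment inside $\cN_x$. They form a nonempty open
subset of the connected set $\cN_x\times\cN_x$. This subset is also closed, because on such a segment
$\psi$ is bounded by its values at the ends.
\end{proof}

\begin{prop}\label{hconvex}
Let $p_\tau$ be an affinely parametrized segment in $\cN_x$, with $|p_\tau|=\tanh t_\tau$ and
$y_\tau=E_x(p_\tau)$. For $x'\in M$, put
\[
h(\tau)=l(t_\tau)-c(x',y_\tau).
\]
Fix $\tau_0$ and $y=y_{\tau_0}$. Let $q\in\cN_y$ correspond to the reverse of the geodesic defined by
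$p_{\tau_0}$, and let $q'\in\cM_y$ satisfy $E_y(q')=x'$. Then, in the barrier sense,
\[
\ddot h(\tau_0)\geq\tfrac\kappa2|q-q'|^2|\dot y|^2.
\]
In particular $h$ is convex.
\end{prop}

\begin{proof}
For $r\in\cN_y$, let $c_r$ be the branch of $c(E_y(r),\cdot)$ defined by $r$. Its gradient at $y$ is
$-r$ and its Hessian is $F(r)$. Hence
\[
\phi(r):=\frac{d^2}{d\tau^2}\Big|_{\tau_0}c_r(y_\tau)=F(r)(\dot y,\dot y)-\ip r{D_\tau\dot y}.
\]
Let $\hat c$ be the branch near $(x,y)$ defined by $p_{\tau_0}$. For $r$ near $q$ we have
$c_r=\hat c(E_y(r),\cdot)$. Since $-\nabla_x\hat c(x,y_\tau)=p_\tau$ is affine in $\tau$, the point $q$
is critical for $\phi$. By Theorem \ref{concave} and Lemma \ref{Nconvex},
\begin{equation}\label{phi}
\phi(q)-\phi(r)\geq\tfrac\kappa2|q-r|^2|\dot y|^2\qquad(r\in\cN_y).
\end{equation}
Near $\tau_0$ we have $l(t_\tau)=c_q(y_\tau)$. If $q'\in\cN_y$, then $c_q(y_\tau)-c_{q'}(y_\tau)$ is
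the required barrier.

Otherwise we use Calabi's trick. Let $t'=d(x',y)>0$, let $r=\tanh(t'-\delta)\,q'/|q'|\in\cI_y$, and let
$\rho=d(E_y(r),\cdot)$. Then $l(\delta+\rho)$ touches $c(x',\cdot)$ from above at $y$. Its second
derivative along $y_\tau$ is
\[
\phi(r)+\big(l''(t')-l''(t'-\delta)\big)\dot\rho^2+\big(l'(t')-l'(t'-\delta)\big)\ddot\rho.
\]
The coefficient of $\ddot\rho$ is positive and $O(\delta)$. By Hessian comparison, $\ddot\rho$ is bounded
above as $\delta\to0$. So the expression is at most $\phi(r)+O(\delta)$, and (\ref{phi}) applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $p_0,p_1\in\cI_x$. The segment between them lies in $\cN_x$. With $x'=x$, the function $h$ is convex
and nonnegative, and it vanishes at both ends. So $h=0$, which means that the segment lies in $\cM_x$.
The same holds for all nearby endpoints, so the segment lies in the interior $\cI_x$. On $\cI_x$ we have
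$l(t_\tau)=c(x,y_\tau)$, and the second assertion follows from Proposition \ref{hconvex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cut}]
The function $\min(t_{cut},r)$ depends only on the metric near the closed ball of radius $r$ about $x$.
By doubling a compact domain and extending the metric, we may assume that $M$ is closed. After
rescaling, (\ref{hyp1}) holds with $\eps=\eps_n$. The gauge function of the convex set $\cI_x$ is
\[
w\mapsto|w|\coth t_{cut}(w/|w|).
\]
It is convex, so $\coth t_{cut}$ is Lipschitz and semiconvex on the unit sphere. The inverse of $\coth$
is smooth and decreasing on $(1,\infty)$, and hence $t_{cut}$ is semiconcave.
\end{proof}

\section{Regularity of optimal maps on closed manifolds}

In this section $M$ is closed, and the constants $C$ may depend on $M$ and on the densities. The union
of the sets $\cM_x$ is compact, and on it $t$ is at most the diameter of $M$. Write
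$\cD(p)=|\det dE_x(p)|$. It is the product of $|\det A|/t^n$ with a smooth positive function of $p$.

We begin with bounded densities.

\begin{lem}\label{middle}
Let $p_\tau$, $0\leq\tau\leq1$, be a segment of length $L>0$ in $\cI_x$. Then
$|dE_x(p_\tau)^{-1}|\leq CL^{-2}$ for $\frac14\leq\tau\leq\frac34$.
\end{lem}

\begin{proof}
Let $\lambda(\tau)\geq1$ be the largest eigenvalue of $2\Id-F(p_\tau)$, and let $\xi$ be a unit
eigenvector for it. If $t\leq T$, then $\lambda\leq C$. If $t\geq T$, then $\lambda\leq C(1+m)$ by
(\ref{compare}). So Theorem \ref{concave} and Lemma \ref{far} give
$\ddot\lambda\geq C_1^{-1}L^2\lambda^2$ in the barrier sense, for some constant $C_1$.

For large $C_2$, the function $b=C_2L^{-2}\tau^{-2}(1-\tau)^{-2}$ satisfies
$\ddot b\leq C_1^{-1}L^2b^2$. Hence $\lambda-b$ cannot have a positive maximum, and $\lambda\leq b$.
Finally, $|dE_x^{-1}|\leq C\lambda$ by (\ref{compare}).
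\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}(1)]
Let $\Gamma$ be the support of an optimal plan. It is $c$-monotone \cite[chapter 5]{Vi}, that is,
$c(x,y)+c(x',y')\leq c(x,y')+c(x',y)$ for $(x,y),(x',y')\in\Gamma$.

Take $(x,y_0),(x_1,y_1)\in\Gamma$ with $y_0\neq y_1$ and $r=d(x,x_1)\leq1/4$. Choose $p_i\in\cM_x$ with
$E_x(p_i)=y_i$. Put $L=|p_1-p_0|$ and $p_\tau=(1-\tau)p_0+\tau p_1$. For $x'\in M$, write
$\rho=d(x,x')$ and
\[
h(p)=c(x,E_x(p))-c(x',E_x(p)).
\]
This function is convex on $\cM_x$. Since $c$ is $1$-Lipschitz in each variable, $|h|\leq\rho$. We claim
that
\begin{equation}\label{gain}
h(p_\tau)\leq\max\{h(p_0),h(p_1)\}-C^{-1}L^6\rho^2\qquad(\tfrac14\leq\tau\leq\tfrac34).
\end{equation}
By continuity it suffices to prove this for $p_0,p_1\in\cI_x$. In Proposition \ref{hconvex} we then have
$|q-q'|\geq\rho/C$, because $E_y$ is uniformly Lipschitz on $\cM_y$. By Lemma \ref{middle},
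$|\dot y|\geq L^3/C$ on the middle half of the segment. The claim follows.

Let $\delta>0$ satisfy $\sqrt r\leq\delta\leq1/2$. Fix $r_0>0$ such that every $\cI_x$ contains the ball
of radius $r_0$ about the origin, and set
\[
U=\{(1-\delta)p_\tau+\delta w:\tfrac14\leq\tau\leq\tfrac34,\ |w|<r_0\}.
\]
The volume of $U$ is at least $L\delta^{n-1}/C$. Each of its points lies in the middle half of a segment
in $\cI_x$ of length at least $L/2$. By Lemma \ref{middle}, $\cD\geq L^{2n}/C$ on $U$, and so
\[
\nu(E_x(U))\geq C^{-1}L^{2n+1}\delta^{n-1}.
\]

Suppose that $(x',E_x(p))\in\Gamma$ with $p=(1-\delta)p_\tau+\delta w\in U$. Monotonicity gives
$h(p_0)\leq h(p)$ and $h(p_1)\leq h(p)+2r$. Convexity gives $h(p)\leq h(p_\tau)+2\delta\rho$. Combining
these with (\ref{gain}), we get
\[
C^{-1}L^6\rho^2\leq2\delta^2+2\delta\rho,
\]
and hence $\rho\leq CL^{-6}\delta$. All the mass of $E_x(U)$ therefore comes from a ball of this radius
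about $x$, so $\nu(E_x(U))\leq CL^{-6n}\delta^n$. Thus $L^{8n+1}\leq C\delta$. Letting $\delta$ decrease
to $\sqrt r$ gives
\[
d(y_0,y_1)\leq CL\leq Cr^{1/(16n+2)}.
\]
So $\Gamma$ is the graph of a H\"older map, and by symmetry it is also a H\"older graph over the second
factor. The average of two optimal plans is optimal, so the plan is unique.
\end{proof}

For smooth densities we use the method of continuity. Call $u\in C^2(M)$ \emph{admissible} if, at every $x$,
\[
\nabla u(x)\in\cI_x,\qquad W:=\nabla^2u+F(\nabla u)>0.
\]
This is an open condition. Put $\varphi_u(x)=E_x(\nabla u(x))$. Differentiating the identity
$\nabla u+\nabla_xc(x,\varphi_u)=0$ gives $d\varphi_u=dE_x\circ W$.

\begin{lem}\label{admissible}
If $u$ is admissible, then $\varphi_u$ is a diffeomorphism. For each $y$, the function $u+c(\cdot,y)$
attains its minimum only at $\varphi_u^{-1}(y)$.
\end{lem}

\begin{proof}
The map $\varphi_u$ is a local diffeomorphism, hence a covering. It is homotopic to the identity, so it
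has one sheet. Let $x$ be a minimum point and let $p\in\cM_x$ satisfy $E_x(p)=y$. Since $-p$ is a
supergradient of $c(\cdot,y)$ at $x$, we have $p=\nabla u(x)$. So $\varphi_u(x)=y$.
\end{proof}

By Kantorovich duality, $\varphi_u$ is then the unique optimal map from $\mu$ to its image measure. That
measure is $\nu$ exactly when
\begin{equation}\label{MA}
\log\det W+\log\cD(\nabla u)=\log f-\log g(\varphi_u).
\end{equation}

\begin{prop}\label{C2}
Every smooth admissible solution of (\ref{MA}) satisfies $|\nabla^2u|\leq C$ and $\cD(\nabla u)\geq1/C$.
The constant depends only on $M$ and the $C^2$ norms of $\log f$ and $\log g$.
\end{prop}

\begin{proof}
We have $|\nabla u|<1$ and $\nabla^2u>-F\geq-\Id$. Let $\Lambda$ be the maximum of $\nabla^2u(e,e)$ over
all unit vectors, attained at $e\in T_{x_0}M$. We may assume that $\Lambda$ is large, so that
$|\nabla^2u|\leq C\Lambda$. At $x_0$ we have $\nabla^2u\,e=\Lambda e$ and, for every $\zeta$,
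\[
(\nabla_\zeta\nabla^2u)(e,e)=0,\qquad(\nabla^2_{\zeta,\zeta}\nabla^2u)(e,e)\leq0.
\]
We work in a parallel frame along $x(\tau)=\exp_{x_0}(\tau e)$ and put $p(\tau)=\nabla u(x(\tau))$. The
Ricci identities give, at $\tau=0$,
\begin{equation}\label{ricci}
\dot p=\Lambda e,\qquad|\ddot p|\leq C,\qquad\frac{d^2}{d\tau^2}\nabla^2u\leq C\Lambda\,\Id.
\end{equation}
Consequently, if the first two derivatives of a function $\phi(\tau,p)$ are bounded by $b$, then
\begin{equation}\label{total}
\frac{d^2}{d\tau^2}\phi(\tau,p(\tau))=\Lambda^2\partial_e^2\phi+O(b\Lambda).
\end{equation}

We claim that, for large $\Lambda$,
\begin{equation}\label{claims}
\frac{d^2}{d\tau^2}F\leq-\frac\kappa2\Lambda^2\,\Id,\qquad
\frac{d^2}{d\tau^2}\log\cD\leq\Lambda^2\big(C-C^{-1}\cD^{-1/n}\big).
\end{equation}
Suppose first that $t\leq T$ at $p(0)$. In this region $F$ and $\log\cD$ have bounded derivatives, and
the claim follows from (\ref{total}) and Theorem \ref{concave}.

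Now let $t\geq T$ and fix $\xi$. Define $\Phi(\tau,p)$ by (\ref{Phi}), with the same curves $X_t$ but
with the curvature along the geodesics issuing from $x(\tau)$. By Lemma \ref{index}, this function
still touches $F(\xi,\xi)$ from above. It is quadratic in $(a,J'(t_0))$, with coefficients depending
smoothly on parameters which range over a compact set. So its first two derivatives are bounded by
$C(|\xi|^2+m^2)$. Lemma \ref{far} and (\ref{total}) give
\[
\frac{d^2}{d\tau^2}F(\xi,\xi)\leq-\big(\tfrac12\Lambda^2-C\Lambda\big)(|\xi|^2+m^2),
\]
which proves the first inequality in (\ref{claims}). By Lemma \ref{Z}, both $Z$ and
$\log\cD-\log\det Z$ are bounded in $C^2$ as functions of $(\tau,p)$. The same lemma, (\ref{total}), and
the concavity of $\log\det$ give
\[
\frac{d^2}{d\tau^2}\log\cD\leq C\Lambda^2-\big(\tfrac12\Lambda^2-C\Lambda\big)\tr Z^{-1}.
\]
Since $\tr Z^{-1}\geq n(\det Z)^{-1/n}\geq C^{-1}\cD^{-1/n}$, the second inequality follows.

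By (\ref{ricci}) and (\ref{claims}), $\ddot W\leq-\frac\kappa4\Lambda^2\Id$ for large $\Lambda$. Now
differentiate (\ref{MA}) twice in $\tau$. The right side contributes at least $-C\Lambda^2$, and
$\log\det W$ contributes at most $\tr(W^{-1}\ddot W)$. Dividing by $\Lambda^2$, we find
\[
\tr W^{-1}+\cD^{-1/n}\leq C\qquad\text{at }x_0.
\]
So $\cD\geq1/C$ at $x_0$, and (\ref{MA}) gives $\det W\leq C$. Together with the bound on $W^{-1}$, this
gives $W\leq C$. The points of the sets $\cM_x$ where $\cD\geq1/C$ form a compact subset of
$\bigcup_x\cN_x$, so $|F|\leq C$ at $x_0$. Therefore $\Lambda\leq C$.

It follows that $F(\nabla u)>-\nabla^2u\geq-C$ on all of $M$. The lower bound on $\cD$ is now a
consequence of (\ref{compare}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}(2)]
Let $g_\sigma=(1-\sigma)f+\sigma g$. Consider the set of $\sigma\in[0,1]$ for which (\ref{MA}), with
$g_\sigma$ in place of $g$, has a smooth admissible solution of mean zero. It contains $0$, with $u=0$.

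This set is open. By Lemma \ref{admissible}, the map
\[
(u,\sigma)\mapsto g_\sigma(\varphi_u)\,|\det d\varphi_u|-f
\]
sends admissible $C^{2,\alpha}$ functions to $C^\alpha$ functions of mean zero. At a solution, its
derivative in $u$ is $\psi\mapsto\operatorname{div}(fW^{-1}\nabla\psi)$. This is an isomorphism between the
subspaces of mean zero. The implicit function theorem and elliptic regularity give openness.

This set is also closed. By Proposition \ref{C2}, the graphs of $\nabla u$ stay in a fixed compact subset of
$\bigcup_x(\cM_x\cap\cN_x)$, and (\ref{MA}) gives $C^{-1}\leq W\leq C$. So the equation is uniformly
elliptic and concave in $\nabla^2u$, and its coefficients are smooth on this compact set. The Evans-Krylov
and Schauder estimates \cite[chapter 17]{GT} bound all derivatives of $u$. A sequence of solutions
therefore has a subsequence converging to a smooth solution $u$ with $W>0$ and
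$\nabla u(x)\in\cM_x\cap\cN_x$. By Lemma \ref{admissible} and passage to the limit, each $x$ minimizes
$u+c(\cdot,\varphi_u(x))$. As in the proof of that lemma, $\nabla u(x)$ is then the only point of $\cM_x$
which $E_x$ maps to $\varphi_u(x)$. Hence $\nabla u(x)\in\cI_x$, and $u$ is admissible.

So there is an admissible solution for $\sigma=1$, and Lemma \ref{admissible} finishes the proof.
\end{proof}

\section{Perturbations of the Euclidean plane}

\begin{proof}[Proof of Theorem \ref{sharp}]
It suffices to treat $n=2$, since the computation below is unchanged in a product with $\Real^{n-2}$. Let
$\beta$ be a smooth function supported in $[-\frac14,\frac14]$ with $|\beta|\leq\frac12$ and
$\beta(s)=s^4$ near $0$. Consider the metric
\[
\omega(x_2)^2dx_1^2+dx_2^2,\qquad\omega(s)=1+\sum_{j\geq1}(-1)^jj^{-3}\beta(j(s-j)).
\]
It is uniformly equivalent to the Euclidean metric, and the first three derivatives of $\omega$ are
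bounded. So the curvature $K=-\omega''/\omega$ and its gradient are bounded. Bounded curvature and a
lower bound on the volumes of unit balls give a positive lower bound on the injectivity radius \cite{CGT}.
We work at a fixed distance $t>0$ below this bound.

The line $x_2=j$ is a geodesic, and near it
\[
K=-12(-1)^jj(x_2-j)^2+O((x_2-j)^6).
\]
Let $e_1,e_2$ be the coordinate vectors at $(0,j)$, and let $v=e_1\cos\theta+e_2\sin\theta$. Since $K$
vanishes on the line, the geodesic in the direction $v$ has $x_2-j=s\theta+O(\theta^2)$. For a unit normal
vector, the minimum of the index form is therefore
\[
\frac1t-\int_0^t\Big(1-\frac st\Big)^2K\,ds+O(\theta^4)
=\frac1t+\frac25(-1)^jjt^3\theta^2+O(\theta^3).
\]
The error is smooth in $(t,\theta)$, and so it does not affect second derivatives at $\theta=0$.

Formula (\ref{F}) holds for any $l$, with $p=l'(t)v$. Take $p=l'(t)e_1$ and the orthogonal vectors
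$\xi=e_1+e_2$ and $\eta=e_1-e_2$. Then $\dot\theta^2=l'(t)^{-2}$, and
\[
\MTW_{(0,j)}(\xi,p,\eta)=\MTW^0(\xi,p,\eta)-\frac{6(-1)^jjt^3}{5\,l'(t)}.
\]
Here $\MTW^0$ is the value for the Euclidean metric, which does not depend on $j$. The right side is
negative for all large $j$ of one parity.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{growth}]
Suppose that $Y''+PY=G$ on an interval of length at most $t+1$, where $|P|\leq C\eps$. Comparison with
$y''=C\eps y+\sup|G|$ gives, for any $s_0$ in the interval,
\begin{equation}\label{gronwall}
\sup(|Y|+|Y'|)\leq\Theta(t)\big(|Y(s_0)|+|Y'(s_0)|+\sup|G|\big).
\end{equation}
This proves (2).

For (1), let $w_\tau=w+\tau\zeta$ with $|\zeta|=1$, and consider the geodesics $\exp_x(sw_\tau)$,
$0\leq s\leq1$. We take components in orthonormal frames which are parallel in $s$ and fixed at $s=0$. Let
$Y$ be the variation field and let $\Omega$ be the connection matrix in the direction $\tau$. Then
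\begin{gather*}
\partial_s^2Y+R(Y,w_\tau)w_\tau=0,\qquad Y|_{s=0}=0,\qquad\partial_sY|_{s=0}=\zeta,\\
\partial_s\Omega=R(w_\tau,Y),\qquad\Omega|_{s=0}=0,\\
\partial_\tau R=\nabla R*Y+R*\Omega,\qquad\partial_\tau(\nabla R)=\nabla^2R*Y+\nabla R*\Omega,
\end{gather*}
where $*$ denotes fixed bilinear contractions. After rescaling $s$ by $1+|w|$, estimate (\ref{gronwall})
bounds $Y$ by $\Theta(|w|)$. Hence $\Omega$ is bounded by $\Theta$, and $\partial_\tau R$ and
$\partial_\tau(\nabla R)$ are bounded by $\eps\Theta$.

Differentiating the first two lines in $\tau$ gives equations of the same form for $\partial_\tau Y$ and
$\partial_\tau\Omega$, with zero initial data and with source terms bounded by $\Theta$. So these are
bounded by $\Theta$ too. Differentiating the formula for $\partial_\tau R$ now gives
$|\partial_\tau^2R|\leq\eps\Theta$. At $s=1$ the components of $R$ are those of $\cR(w_\tau)$, and (1)
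follows.

For (3), differentiate $A''+K_{s,v}A=0$ once and twice in $v$, and apply (1) and (\ref{gronwall}). The
derivatives in $t$ are then read off from the equation.
\end{proof}

\end{document}
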